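\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\A{{\mathbb A}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bc{\backslash}
\def\lra{\leftrightarrow}
\def\lj{|{\bf LJ}|}
\def\G{{\bf G}}
\def\w{{\bf w}}
\def\uu{{\bf u}}
\def\M{{\mathcal M}}
\def\HS{{\mathcal H}^S}
\def\tr{{\rm tr}}
\def\vol{{\rm vol}}

\begin{document}

\title[Global Jacquet-Langlands over function fields]
{The global Jacquet-Langlands correspondence for all inner forms of $GL(n)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $D$ be a central division algebra of dimension $d^2$ over a global field of positive characteristic. We prove the global Jacquet-Langlands correspondence between $GL_n(D)$ and $GL_{nd}$ for every $n$, with no condition on $D$ or on the representations. The case $n=1$ and the case of number fields were known, so the correspondence now holds for every central simple algebra over every global field. We deduce multiplicity one, strong multiplicity one, and the classification of the cuspidal and residual spectra of $GL_n(D)$.

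\tableofcontents

\section{Introduction}

The purpose of this paper is to establish the global Jacquet-Langlands correspondence in the case where it was still missing, that of an arbitrary inner form of the general linear group over a function field. We begin with the results.

Let $F$ be a global field of characteristic $p>0$, with ring of ad\`eles $\A$. Let $D$ be a central division algebra of dimension $d^2$ over $F$, let $d_v$ be its index at the place $v$, and let $V$ be the finite set of places where $d_v>1$. Write $G_n=GL_n$ and $G'_n=GL_n(D)$. Let $DS_n$ and $DS'_n$ be the sets of discrete series of $G_n(\A)$ and $G'_n(\A)$. At a place $v\in V$ there is a map $\lj_v$, characterized by a character identity, from the $d_v$-compatible irreducible unitary representations of $G_{nd}(F_v)$ to the irreducible unitary representations of $G'_n(F_v)$ (theorem \ref{local}). An element $\pi$ of $DS_{nd}$ is {\bf $D$-compatible} if $\pi_v$ is $d_v$-compatible for all $v\in V$. We prove (theorem \ref{main}):

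\medskip
\noindent{\bf Theorem.} {\it Let $n\geq 1$.

{\rm (a)} For each $\pi'\in DS'_n$ there is a unique $\G(\pi')\in DS_{nd}$ with the same local components as $\pi'$ outside $V$. The map $\G$ is a bijection from $DS'_n$ onto the set of $D$-compatible discrete series, and $\lj_v(\G(\pi')_v)=\pi'_v$ for all $v\in V$.

{\rm (b)} The discrete spectrum of $G'_n(\A)$ satisfies multiplicity one and strong multiplicity one.}
\medskip

We then classify the cuspidal and the residual representations of $G'_n(\A)$, and we show that the cuspidal support of an automorphic representation is unique (proposition \ref{classif}). Combined with the work of L. Lafforgue, this parametrizes the cuspidal representations of $G'_n(\A)$ by Galois representations and determines the tempered discrete series (corollary \ref{galois}).

The correspondence goes back to [JL] and [DKV]. Over number fields the theorem is due to Badulescu [Ba1] when $D$ splits at the infinite places, and to Badulescu and Renard [BRe] in general. The classification in [Ba1] is completed by an appendix of Grbac. Both papers rest on the comparison of invariant trace formulas in [AC]. We do not reprove their results. In characteristic $p$, correspondences under local hypotheses appear for instance in [LRS]. The closest result to ours is that of Badulescu and Roche [BRo], who prove the theorem for $n=1$ with the trace formula of [Laf1]. They explain that this restriction comes from the formula not being invariant. To our knowledge the case $n\geq 2$, $D\neq F$, where both groups have continuous spectrum, has remained open.

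We use neither an invariant trace formula nor a fine spectral expansion. The proof has three steps.

First we construct local test functions, which we call balanced. For these functions the traces of $G_{nd}$ and $G'_n$, truncated to a large compact set, are exactly equal. The idea of comparing non-invariant trace formulas is due to Labesse [Lab]; for inner forms over number fields, see the work of Lu [Lu] and that of Chaudouard cited there. Our truncation is the one by Harder-Narasimhan polygons used in [Laf1].

Next we apply high powers of a Hecke operator. The truncation costs a polynomial factor, and the Hecke operator gains an exponential one. This gives a character identity for each system of Hecke eigenvalues which occurs in neither continuous spectrum. Operators that isolate part of the spectrum are used, in other ways, in [LV] and [BLZZ].

Finally we show that no discrete series of $G'_n(\A)$ has the Hecke eigenvalues of the continuous spectrum. In [Ba1] this comes from the explicit coefficients in the discrete part of the trace formula. Here it comes from poles of Eisenstein series on larger groups. The tools are Langlands' Euler products [La1], a positivity argument as in [JS], and the concave envelope familiar from the Langlands classification.

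Sections 2 and 4 collect the local and global results that we quote. Balanced functions are constructed in section 3. The global statements are proved in section 5.

\section{Basic facts and notations (local)}

In this section and the next, $F$ is a non-Archimedean local field and $D$ is a central division algebra of dimension $d^2$ over $F$, with ring of integers $O_D$. Set $N=nd$, $G=GL_N(F)$, $G'=GL_n(D)$ and $K'=GL_n(O_D)$. We give $K'$ volume one. The absolute value of the reduced norm is written $\nu$, and $\times$ denotes normalized parabolic induction. Definitions made for $G'$ apply to $G$, which is the case of a split algebra.

\subsection{Conjugacy classes and orbital integrals}

An element $g'\in G'$ is {\bf regular semisimple} if its reduced characteristic polynomial $Q$ is separable. Its conjugacy class is then determined by $Q$, and its centralizer is $T=F[g']^\times\simeq (F[X]/(Q))^\times$. A separable monic polynomial of degree $N$ with $Q(0)\neq 0$ comes from $G'$ if and only if $d$ divides the degrees of all its irreducible factors ([BRo], 2.1). We write $g\lra g'$ if $g\in G$ and $g'\in G'$ are regular semisimple with the same polynomial. Their centralizers are then identified, and we give them the same Haar measure.

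Test functions are locally constant with compact support. Set $\Phi(f',g')=\int_{T\bc G'}f'(x^{-1}g'x)dx$. For test functions $f$ and $f'$ supported on regular semisimple elements, $f\lra f'$ means that $\Phi(f,g)=\Phi(f',g')$ when $g\lra g'$, and that $\Phi(f,g)=0$ when $g$ corresponds to no element of $G'$.

\subsection{Transfer of unitary representations}\label{transfer}

The character of an irreducible representation $\pi'$ of $G'$ is a locally constant function $\chi_{\pi'}$ on the regular semisimple set. In all characteristics it is locally integrable and represents the trace ([Le1], [Le2], [Ba2]). Hence the functions $\chi_{\pi'}$ are linearly independent. The same follows for finite products of such groups.

An irreducible representation $\pi$ of $G$ is {\bf $d$-compatible} if $\chi_\pi(g)\neq 0$ for some pair $g\lra g'$. The next theorem is proved in [Ba1] in characteristic zero and in [BHLS] in characteristic $p$; see also [BRo], section 2.

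\begin{theo}\label{local}
If $\pi$ is irreducible, unitary and $d$-compatible, there are a unique irreducible unitary representation $\lj(\pi)$ of $G'$ and a unique sign $\varepsilon$ such that $\chi_\pi(g)=\varepsilon\chi_{\lj(\pi)}(g')$ whenever $g\lra g'$.
\end{theo}

The following complement is needed only for the classification. Let $\gamma=\prod_i\nu^{e_i}\delta_i$ be a unitary generic representation, where $\delta_i$ is a square integrable representation of $GL_{l_ip_i}(F)$ built from a cuspidal representation of $GL_{p_i}(F)$. Let $s_{\gamma,d}$ be the least $s\geq1$ such that $d\mid sp_i$ for all $i$ with $d\nmid l_ip_i$. Then the Langlands quotient of $\prod_{j=0}^{k-1}\nu^{\frac{k-1}{2}-j}\gamma$ lives on a group of size divisible by $d$ and is $d$-compatible if and only if $s_{\gamma,d}\mid k$ ([Ta], [Ba1] section 3, [BHLS]).

\section{Local results}

\subsection{Balanced functions}

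Let $M=\prod_{i=1}^kGL_{n_i}(D)$ be a standard Levi subgroup of $G'$. Define $H_M:M\to\R^k$ by $H_M(m)=(\log\nu(m_i))_i$. Its image is $(\log|F^\times|)^k$. We extend it to $MK'$ by $H_M(m\kappa)=H_M(m)$. If $\gamma\in M$ is regular semisimple in $G'$, its centralizer $T_\gamma$ lies in $M$ and contains the center of $M$. So $H_M(M)/H_M(T_\gamma)$ is finite.

A test function $f'$ supported on regular semisimple elements is {\bf balanced} if, for all such $M$ and $\gamma$:

(i) $f'(x^{-1}\gamma x)=0$ unless $x\in MK'$;

(ii) the image of the measure $f'(x^{-1}\gamma x)dx$ under $H_M:T_\gamma\bc MK'\to H_M(M)/H_M(T_\gamma)$ is invariant by translations.

\subsection{Transfer of balanced functions}

\begin{prop}\label{balanced}
Let $g\lra g'$. Let $\Pi$ and $\Pi'$ be finite sets of irreducible representations of $G$ and $G'$. There exist balanced functions $f\lra f'$ and a constant $C>0$ such that
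$$\tr\,\pi(f)=C\chi_\pi(g)\quad(\pi\in\Pi),\qquad \tr\,\pi'(f')=C\chi_{\pi'}(g')\quad(\pi'\in\Pi').$$
\end{prop}

{\bf Proof.} After conjugation, $g'$ lies in a standard Levi subgroup $L$ and each of its blocks has irreducible characteristic polynomial. The idempotents of $F[g']$ are then the sums of block idempotents of $L$. Let $T$ be the centralizer of $g'$, identified with that of $g$. Choose a compact open neighborhood $\omega$ of $g'$ in $T$ whose elements are regular semisimple, with pairwise distinct characteristic polynomials. We take $\omega$ so small that the characters of the elements of $\Pi$ and $\Pi'$ are constant on it.

Let $Y\subset L$ be a set of representatives of $H_L(L)/H_L(T)$. For $l\in Y$ set
$$\Omega_l=\{\kappa^{-1}l^{-1}\theta l\kappa:\ \theta\in\omega,\ \kappa\in K'\}.$$
This set is compact. It is open because $(x,\theta)\mapsto x^{-1}\theta x$ is a submersion on $G'\times\omega$. Define
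$$f'=\frac{1}{|Y|}\sum_{l\in Y}\vol(T\bc TlK')^{-1}\,1_{\Omega_l}.$$
For $\theta\in\omega$, the choice of $\omega$ gives
\begin{equation}\label{support}
x^{-1}\theta x\in\Omega_l\iff x\in TlK'.
\end{equation}
So $\Phi(f',\cdot)$ is $1$ on $\omega$, and it is $0$ on the classes which do not meet $\omega$. The same construction in $G$, with the same $\omega$, gives a function $f\lra f'$. The Jacobian in the Weyl integration formula depends only on the characteristic polynomial. Its integral over $\omega$ is the required constant $C$.

Let us check that $f'$ is balanced; the case of $f$ is the same. We may assume that $\gamma=y\theta y^{-1}\in M$ with $\theta\in\omega$. The block idempotents $\epsilon_i$ of $M$ commute with $\gamma$, so they belong to $F[\gamma]$. Hence the $y^{-1}\epsilon_iy$ belong to $F[\theta]=F[g']$, and they are sums of block idempotents of $L$. There is therefore a permutation matrix $w\in K'$ with $w^{-1}\epsilon_iw=y^{-1}\epsilon_iy$ for all $i$. Then $y=mw$ with $m\in M$, and $wLw^{-1}\subset M$.

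By (\ref{support}), $f'(x^{-1}\gamma x)dx$ is the average over $l\in Y$ of measures of equal mass carried by the sets
$$yTlK'=T_\gamma\,m\,(wlw^{-1})K'.$$
This proves (i). On such a set $H_M$ is congruent to $H_M(m)+H_M(wlw^{-1})$ modulo $H_M(T_\gamma)$. The map $l\mapsto H_M(wlw^{-1})$ induces a surjective homomorphism $H_L(L)/H_L(T)\to H_M(M)/H_M(T_\gamma)$. This proves (ii).\qed

\section{Basic facts and notations (global)}

We return to the notation of the introduction. Let $q$ be the cardinality of the field of constants of $F$. At each place fix an isomorphism $D\otimes F_v\simeq M_{d/d_v}(D_v)$, where $D_v$ is a division algebra. We require that a fixed $F$-basis of $D$ span $M_d(O_v)$ for almost all $v$. Then $G'_n(F_v)=GL_{nd/d_v}(D_v)$. We use the compact subgroups $K'_v$ and the measures of section 2, and set $K'=\prod_vK'_v$. Standard Levi subgroups of $G'_n$ are standard at every place. For $v\notin V$ the groups $G'_n(F_v)$ and $G_{nd}(F_v)$ are identified. As before, what is said of $G'_n$ applies to $G_n$, and we then drop the primes.

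\subsection{Discrete series and Hecke characters}\label{spectral}

A {\bf discrete series} is an irreducible subrepresentation of the space of square integrable functions on $G'_n(F)\bc G'_n(\A)$, modulo the center, with a given unitary central character. Its multiplicity $m(\pi')$ is finite. Cuspidal representations are always taken unitary.

A finite set $S$ of places is {\bf large} if $S\supset V$ and $|F_S^\times|=|\A^\times|$. Every finite set of places is contained in a large one. Let $\HS$ be the spherical Hecke algebra of $G'_n(\A^S)=G_{nd}(\A^S)$. A representation which is spherical outside $S$ defines a character of $\HS$. We say that a character of $\HS$ is {\bf Eisenstein for} $G'_n$ if it comes from $\pi'_1\times\dots\times\pi'_r$, where $r\geq2$ and the $\pi'_i$ are discrete series, spherical outside $S$.

Given $S$, fix an id\`ele $a$ with $|a|>1$, supported at one place outside $S$. Set $J=a^\Z$ and $X'=G'_n(F)J\bc G'_n(\A)$. Let $U=U_SK'^S$ be an open subgroup of $K'$. The spectral decomposition of Langlands and Morris ([MW2], VI.2; [Laf1], VI.1) writes $L^2(X')^U$ as the orthogonal sum of two parts. The discrete part is finite dimensional. The continuous part embeds in a finite sum of direct integrals of the $U$-invariants of representations $\nu^{it_1}\pi'_1\times\dots\times\nu^{it_r}\pi'_r$, with $r\geq 2$ and $(t_1,\dots,t_r)$ in a compact set. In particular:

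\medskip
(S) {\it There is a compact set of Eisenstein characters such that the norm of each $h\in\HS$ on the continuous part is at most the maximum of $|c(h)|$ for $c$ in this set.}
\medskip

The topology on characters is that of pointwise convergence.

\subsection{The discrete spectrum of $G_n$}\label{split}

A {\bf letter} is a representation $\nu^e\tau$, where $\tau$ is a cuspidal representation of some $G_m(\A)$ and $e\in\R$. We call $e$ its exponent. A finite multiset $A$ of letters defines, at almost every place, a spherical representation $A_v$, namely the spherical subquotient of the induced representation. By [JS], II, theorem 4.4, $A$ is determined by almost all the $A_v$. We write unions of multisets additively. The {\bf mean} of $A$ is the average of its exponents, weighted by the sizes $m$.

For $k\geq1$ define the {\bf segment}
$$[k]_\tau=\{\nu^{-\frac{k-1}{2}}\tau,\ \nu^{-\frac{k-3}{2}}\tau,\dots,\ \nu^{\frac{k-1}{2}}\tau\}.$$
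By [MW1] and [Sh], the discrete series of the groups $G_n(\A)$ have multiplicity one and are in bijection with the segments. The one attached to $[k]_\tau$ is written $MW(\tau,k)$. Its component at $v$ is the Langlands quotient of $\prod_{j=0}^{k-1}\nu^{\frac{k-1}{2}-j}\tau_v$.

A multiset is {\bf centered} if it is a sum of segments. Such a multiset has three evident properties.

(C1) Its exponents are symmetric about $0$, and its mean is $0$.

(C2) The number of its segments is the number of its letters of exponent $0$ or $\frac12$.

(C3) Two consecutive values of its exponents differ by at most $1$.

We also need the following fact. If $\tau_1$ and $\tau_2$ are cuspidal and spherical outside $S$, then $L^S(z,\tau_1\times\tilde\tau_2)$ is finite and non-zero for real $z\geq1$, except for a simple pole at $z=1$ when $\tau_1\simeq\tau_2$ ([JS]; [Laf2], theorem VI.10 and appendix B).

\subsection{Cuspidal components of automorphic forms}

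Let $\varphi$ be an automorphic form on $G'_n(\A)$, and let $P$ be the standard parabolic subgroup with blocks $n_1,\dots,n_r$. The cuspidal part of the constant term $\varphi_P$ is a finite sum of components, indexed by sequences
$$\w=(\sigma_1,\dots,\sigma_r),\qquad \sigma_i=\nu^{e_i}\rho'_i,$$
where $e_i\in\R$ and $\rho'_i$ is a cuspidal representation of $G'_{n_i}(\A)$ ([MW2], I.3). The component of index $\w$ is a sum of products of a polynomial in the Harish-Chandra map $H_P$ with a vector of the representation induced from the $\otimes_i\sigma_i$-isotypic cusp forms. If this component is non-zero, we call $\w$ a {\bf word} of $\varphi$. Set $|\w|=\sum n_i$ and $e(\w)=\sum n_ie_i/|\w|$.

\medskip
(W1) A non-zero automorphic form has at least one word ([MW2], I.3.7), and right translation preserves words. So the non-zero vectors of a discrete series $\pi'$, realized in a given space of forms, have the same finite set of words. For each of these, $\pi'$ is a constituent of $\sigma_1\times\dots\times\sigma_r$.

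\medskip
(W2) Suppose that $\varphi\neq0$ has a central character. Then $e(\w)$ has the same value $e$ for all its words. By Langlands' criterion ([MW2], I.4.11), $\nu^{-e}\varphi$ is square integrable modulo the center if and only if $e(\uu)<e$ for every proper non-empty prefix $\uu$ of every word of $\varphi$. In that case $\nu^{-e}\varphi$ generates a sum of discrete series. If $\pi'$ is one of them, the words of $\nu^e\pi'$ are words of $\varphi$.

\medskip
(W3) Suppose that the concatenation $(\w_1,\w_2,\w_3)$ is a word of $\varphi$, with $\w_2$ non-empty. Then there is a non-zero automorphic form $\psi$ on $G'_{|\w_2|}(\A)$, with a central character, such that $(\w_1,\uu,\w_3)$ is a word of $\varphi$ for every word $\uu$ of $\psi$.

\medskip
To see (W3), take the normalized constant term along the parabolic subgroup whose blocks are those of $\w_1$, one block of size $|\w_2|$, and those of $\w_3$. In the outer blocks, project onto the cuspidal component of index $(\w_1,\w_3)$. After a right translation and a suitable choice of the outer variables, we obtain a non-zero automorphic form in the middle variable. Its words have the stated property, by transitivity of constant terms. Its translates by the center span a finite dimensional space, and we take for $\psi$ an eigenvector in this space.

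\subsection{Eisenstein series}\label{eisenstein}

Let $\rho'$ be a cuspidal representation of $G'_m(\A)$ and let $\pi'\in DS'_n$. Let $\phi_z$ be a section of $\nu^z\rho'\times\pi'$ whose restriction to $K'$ does not depend on $z$. Let $E(\phi,z)$ be its Eisenstein series, and let
$$\M(z):\nu^z\rho'\times\pi'\to\pi'\times\nu^z\rho'$$
be the standard intertwining operator. Both are rational in $q^{-z}$, and their leading Laurent coefficients are automorphic forms ([BL], section 2). We use two further facts.

\medskip
(E1) The cuspidal parts of the constant terms of $E(\phi,z)$ are the sums of terms $E_{\w,j}(z)$, where $\w=(\sigma_1,\dots,\sigma_r)$ is a word of $\pi'$ and $0\leq j\leq r$ (the geometric lemma of [BL]). The term $E_{\w,j}(z)$ is the image of the component of $\phi_z$ of index $(\nu^z\rho',\w)$ under the intertwining operator which moves the first block past the next $j$ blocks. Its index is
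$$(\sigma_1,\dots,\sigma_j,\nu^z\rho',\sigma_{j+1},\dots,\sigma_r).$$
The terms with $j=r$ make up the cuspidal parts of the constant terms of $\M(z)\phi_z$.

\medskip
(E2) If $\pi'$ is cuspidal too, a real pole $z_0>0$ of $\M(z)$ is simple, and it can occur only if $\rho'\simeq\pi'$. This is a consequence of the Maass-Selberg relations ([MW2], IV.1.11 and IV.3).

\section{Global results}

\subsection{Global Jacquet-Langlands and multiplicity one}

\begin{theo}\label{main}
{\rm (a)} There is a unique map $\G:DS'_n\to DS_{nd}$ such that $\G(\pi')_v=\pi'_v$ for all $\pi'$ and all $v\notin V$. It is injective, its image is the set of $D$-compatible discrete series, and $\lj_v(\G(\pi')_v)=\pi'_v$ for $v\in V$.

{\rm (b)} One has $m(\pi')=1$ for all $\pi'\in DS'_n$.

{\rm (c)} Two elements of $DS'_n$ which agree at almost all places are equal.
\end{theo}

The proof ends in subsection \ref{end}. In the next three subsections $n$ is fixed, and we write $N=nd$, $G=G_N$ and $G'=G'_n$.

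\subsection{Truncation}

Regard $D^n$ as a right $D$-vector space. Let $\mathcal L=\prod_vM_{d/d_v}(O_{D_v})^n$. This is a compact open subgroup of $D^n\otimes\A$, stable under $K'$. For a $D$-subspace $W$ of $D^n$, set $r(W)=d\dim_DW$, and give $W_\A=W\otimes\A$ the Haar measure for which $W$ has covolume one. For $x\in G'(\A)$ put
$$\deg_xW=\frac1d\log\vol(W_\A\cap x\mathcal L),\qquad p_x(W)=\deg_xW-\frac{r(W)}{N}\deg_xD^n.$$
Then $p_{\gamma zx\kappa}(\gamma W)=p_x(W)$ for $\gamma\in G'(F)$, $z$ central and $\kappa\in K'$. Suppose that $W$ is spanned by vectors of the standard basis, and that $x\in bK'$ where $b$ stabilizes $W_\A$. The module of $b$ on $W_\A$ is $\nu(b|_W)^d$, and $\deg_1W$ is proportional to $r(W)$. Hence
\begin{equation}\label{iwasawa}
p_x(W)=\log\nu(b|_W)-\frac{r(W)}{N}\log\nu(b).
\end{equation}
By the Iwasawa decomposition, $p_x$ takes its values in a discrete subgroup of $\R$. It is bounded above, because $\vol(W_\A\cap x\mathcal L)$ is at most the cardinality of $D^n\cap x\mathcal L$.

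The exact sequence $0\to W_1\cap W_2\to W_1\oplus W_2\to W_1+W_2\to0$ is compatible with our measures. The sum of the groups $W_{i,\A}\cap x\mathcal L$ is contained in $(W_1+W_2)_\A\cap x\mathcal L$. It follows that
\begin{equation}\label{super}
p_x(W_1+W_2)+p_x(W_1\cap W_2)\geq p_x(W_1)+p_x(W_2).
\end{equation}

Set $\|g\|=\sup_{x,W}|p_{xg}(W)-p_x(W)|$. This function is subadditive and invariant under the center. It is bounded on compact sets, since on such a set $z^{-1}\mathcal L\subset g\mathcal L\subset z\mathcal L$ for a fixed id\`ele $z$.

Fix a large set $S$, and let $J$, $X'$ and $U$ be as in \ref{spectral}. For $t\geq0$ set
$$p_{x,t}(W)=p_x(W)-t\,r(W)(N-r(W)),\qquad X'_t=\{x\in X':\ p_{x,t}(W)\leq0\ \text{ for all }W\}.$$
The sets $X'_t$ are stable under $K'$, increase with $t$, and cover $X'$.

\begin{lemme}\label{truncation}
{\rm (a)} The set $X'_t/U$ has $O((1+t)^N)$ elements.

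{\rm (b)} Let $\gamma\in G'(F)$, and suppose that $\|x^{-1}\gamma x\|<2t$. Then $x\in X'_t$ if and only if $p_{x,t}(W)\leq0$ for every $\gamma$-stable subspace $W$.
\end{lemme}

{\bf Proof.} (a) By reduction theory ([MW2], I.2.1), every point of $X'$ is represented by a product $bg$, where $g$ lies in a fixed compact set and $b={\rm diag}(a^{j_1},\dots,a^{j_n})$ with $j_1\geq\dots\geq j_n=0$. For the first coordinate line $W$, formula (\ref{iwasawa}) gives $p_b(W)\geq\frac dn\,j_1\log|a|$. So $bg\in X'_t$ implies $j_1=O(1+t)$. The compact set meets finitely many cosets of $U$, and (a) follows.

(b) Let $W$ be a subspace at which $p_{x,t}$ attains its maximum. It suffices to show that $\gamma W=W$. Put $g=x^{-1}\gamma x$. Then
$$p_x(W)=p_{xg}(\gamma W)\leq p_x(\gamma W)+\|g\|.$$
If $\gamma W\neq W$, the values of $r$ on $W+\gamma W$ and $W\cap\gamma W$ are $r(W)+j$ and $r(W)-j$, with $j\geq1$. By (\ref{super}),
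$$p_{x,t}(W+\gamma W)+p_{x,t}(W\cap\gamma W)\geq2p_{x,t}(W)-\|g\|+2tj^2>2p_{x,t}(W).$$
This contradicts the choice of $W$.\qed

\subsection{Comparison of truncated traces}

Let $R'$ be the regular representation on $L^2(X')$, and let $1_t$ be multiplication by the characteristic function of $X'_t$. For a test function $f'$ on $G'(\A)$, the operator $1_tR'(f')$ has finite rank. Its trace is
\begin{equation}\label{trace}
I'_t(f')=\int_{X'_t}\ \sum_{z\in J}\ \sum_{\gamma\in G'(F)}f'(zx^{-1}\gamma x)\,dx.
\end{equation}
Let $\|f'\|$ be the supremum of $\|g\|$ on the support of $f'$. We define $I_t(f)$ and $\|f\|$ for $G$ in the same way.

\begin{prop}\label{geometric}
For each $v\in S$ let $f_v\lra f'_v$ be balanced functions. Let $h\in\HS$, and set $f=f_S\otimes h$ and $f'=f'_S\otimes h$. If $2t>\max(\|f\|,\|f'\|)$, then $I_t(f)=I'_t(f')$.
\end{prop}

{\bf Proof.} The domain of integration in (\ref{trace}) is compact, and finitely many terms occur. The elements of $J$ are trivial at the places of $S$, so only regular semisimple $\gamma$ contribute. Their conjugacy classes are determined by their characteristic polynomials.

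Fix $z\in J$ and a polynomial $Q=Q_1\cdots Q_k$ which comes from $G'(F)$, the $Q_i$ being irreducible. Choose a representative $\gamma'$ in a standard Levi subgroup $M'$, whose $i$-th block has polynomial $Q_i$. Its centralizer is the torus $T$ defined by $F[X]/(Q)$. The $\gamma'$-stable subspaces of $D^n$ are the sums $W_I$ of blocks, for $I\subset\{1,\dots,k\}$. Put $r_I=r(W_I)=\sum_{i\in I}\deg Q_i$.

Let $H:M'(\A)\to\R^k$ be the sum of the local maps $H_{M'}$. Let $\Gamma=(\log|\A^\times|)^k$ be its image, and let $\Lambda=H(T(\A))$, a subgroup of finite index in $\Gamma$. For $b\in\Gamma$ and $y\in G'(\A^S)$, set $u(b,y)=1$ if
$$\sum_{i\in I}b_i-\frac{r_I}{N}\sum_{i=1}^kb_i+p_y(W_I)\leq t\,r_I(N-r_I)\qquad\text{for all }I,$$
and $u(b,y)=0$ otherwise. For fixed $y$, this function of $b$ is invariant under $H(J)$ and has finite support modulo $H(J)$. By (\ref{iwasawa}),
\begin{equation}\label{equiv}
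u(b,my)=u(b+H(m),y)\qquad(m\in M'(\A^S)).
\end{equation}

Write $x=(x_S,y)$, and suppose that $f'(zx^{-1}\gamma'x)\neq0$. By condition (i) of section 3, $x_S\in M'(F_S)K'_S$, so $H(x_S)$ is defined. By lemma \ref{truncation} (b) and formula (\ref{iwasawa}), $x\in X'_t$ if and only if $u(H(x_S),y)=1$. The contribution of $(z,Q)$ to (\ref{trace}) is therefore
$$\int_{T(F)J\bc G'(\A)}f'_S(x_S^{-1}\gamma'x_S)\,h(zy^{-1}\gamma'y)\,u(H(x_S),y)\,dx.$$

We integrate first over $T(F)J\bc T(\A)$. Let $C_T$ be the volume of the compact group $T(F)\bc(T(\A)\cap\ker H)$. By (\ref{equiv}), the effect is to replace $u(H(x_S),y)$ by
$$C_T\sum_{b\in\Lambda/H(J)}u(H(x_S)+b,y).$$
This depends on $x_S$ only through the class of $H(x_S)$ in $\Gamma/\Lambda$.

We integrate next over $T(F_S)\bc G'(F_S)$. By condition (ii) of section 3, the image in $\Gamma/\Lambda$ of the measure $f'_S(x_S^{-1}\gamma'x_S)dx_S$ is invariant under $H(M'(F_v))$ for every $v\in S$. These subgroups generate $\Gamma$, because $S$ is large. So the image measure is uniform, with total mass $\Phi(f'_S,\gamma')$. The contribution of $(z,Q)$ is thus
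\begin{equation}\label{contribution}
\Phi(f'_S,\gamma')\ \frac{C_T}{[\Gamma:\Lambda]}\int_{T(\A^S)\bc G'(\A^S)}h(zy^{-1}\gamma'y)\sum_{b\in\Gamma/H(J)}u(b,y)\,dy.
\end{equation}

The same computation applies to $G$, for any separable $Q$ with $Q(0)\neq0$. It uses a representative $\gamma$ in the standard Levi subgroup $M$ with blocks $\deg Q_i$.

Suppose that $Q$ comes from both groups. The objects $T$, $C_T$, $\Gamma$, $\Lambda$ and $H(J)$ are the same on both sides. So is $u$, by (\ref{iwasawa}) and the identification $M'(\A^S)=M(\A^S)$. The elements $\gamma$ and $\gamma'$ are conjugate in $M(F_v)$ for all $v\notin S$. They are conjugate in $M(O_v)$ at the places where both are integral and $Q$ has unit discriminant. Hence they are conjugate in $M(\A^S)$. By (\ref{equiv}), the sum over $b$ in (\ref{contribution}) is left invariant under $M(\A^S)$, so the two integrals agree. The orbital integrals agree by hypothesis. The two contributions are therefore equal.

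Suppose finally that $Q$ contributes to $I_t(f)$. Then $\Phi(f_S,\gamma)\neq0$. So, at every place, $d_v$ divides the degree of each irreducible factor of $Q$ over $F_v$. By the Albert-Brauer-Hasse-Noether theorem, each field $F[X]/(Q_i)$ splits $D$. Hence $d$ divides $\deg Q_i$, and this field embeds in $M_{\deg Q_i/d}(D)$ ([Pi], 13.3 and 18.4). Thus $Q$ comes from $G'(F)$, and all contributions have been matched.\qed

\subsection{Isolating a Hecke character}

For a character $c$ of $\HS$, let $\Pi_c\subset DS_N$ and $\Pi'_c\subset DS'_n$ be the sets of discrete series which are spherical outside $S$ and have character $c$. By \ref{split}, $\Pi_c$ has at most one element.

\begin{prop}\label{identity}
Suppose that $S$ is large, that $\Pi'_c$ is finite, and that $c$ is Eisenstein neither for $G$ nor for $G'$. If $g_v\lra g'_v$ for all $v\in S$, then
$$\sum_{\pi\in\Pi_c}\ \prod_{v\in S}\chi_{\pi_v}(g_v)=\sum_{\pi'\in\Pi'_c}m(\pi')\prod_{v\in S}\chi_{\pi'_v}(g'_v).$$
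\end{prop}

{\bf Proof.} We may assume that one of the two sets is non-empty. The value at $a$ of the central character of their elements is determined by $c$. After twisting by a unitary power of $\nu$, we may assume that it is $1$. All these representations then occur in $L^2(X)$ or $L^2(X')$.

At each $v\in S$, apply proposition \ref{balanced} to $g_v\lra g'_v$ and to the local components of the elements of $\Pi_c$ and $\Pi'_c$. This gives functions $f_S$ and $f'_S$. Choose open subgroups $U\subset K$ and $U'\subset K'$, maximal outside $S$, under which they are bi-invariant. Let $P_c$ and $P'_c$ be the orthogonal projections onto the $c$-eigenspaces in the discrete parts of $L^2(X)^U$ and $L^2(X')^{U'}$. We have to show that
\begin{equation}\label{goal}
\tr(R(f_S)P_c)=\tr(R'(f'_S)P'_c).
\end{equation}

Let $\Sigma$ be the union of the two compact sets given by (S) and of the finitely many characters other than $c$ which occur in the two discrete parts. Then $\Sigma$ is compact and $c\notin\Sigma$. All these characters come from unitary representations. So $\HS$ defines an algebra of continuous functions on $\Sigma\cup\{c\}$ which contains the constants, separates points, and is stable under complex conjugation. By the Stone-Weierstrass theorem, there is $h\in\HS$ with $c(h)=1$ and $|c_1(h)|\leq\frac12$ for all $c_1\in\Sigma$.

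Let $h^j$ be the $j$-th convolution power of $h$. On $L^2(X)^U$, the operator $R(h^j)-P_c$ has norm at most $2^{-j}$. By lemma \ref{truncation} (a), $1_t$ has rank $O((1+t)^N)$ on this space. Therefore
$$I_t(f_S\otimes h^j)=\tr(1_tR(f_S)P_c)+O\big((1+t)^N2^{-j}\big),$$
uniformly in $t$ and $j$. The same holds for $G'$.

By subadditivity, $\|f_S\otimes h^j\|$ and $\|f'_S\otimes h^j\|$ are $O(j)$. So there is a constant $C>0$ such that proposition \ref{geometric} applies with $t=Cj$ for all $j\geq1$. Let $j$ tend to infinity. The error terms tend to $0$, the projections $1_t$ tend strongly to the identity, and $P_c$ and $P'_c$ have finite rank. We obtain (\ref{goal}).\qed

\subsection{Weak transfer}

From now on $n$ varies.

\begin{lemme}\label{euler}
Let $\rho'$ and $\pi'$ be as in \ref{eisenstein}, and spherical outside $S\supset V$. Then some matrix coefficient of $\M(z)$ is equal to
$$L^S(z,\rho'\times\tilde\pi')/L^S(z+1,\rho'\times\tilde\pi'),$$
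where the Euler products are formed with the Satake parameters.
\end{lemme}

{\bf Proof.} For large ${\rm Re}\,z$, the operator is the product of the local integrals $\int_{\mathcal N_v}\phi_{z,v}(w^{-1}xg)dx$. Here $w$ is a permutation matrix and $\mathcal N$ is a unipotent radical. Outside $S$ we take spherical sections, and the Gindikin-Karpelevich formula gives the stated quotient ([La1]). At $v\in S$ we take a section which is supported on $P(F_v)w^{-1}(\mathcal N_v\cap K'_v)$ and equal to a fixed non-zero vector on $w^{-1}(\mathcal N_v\cap K'_v)$, where $P$ is the inducing parabolic subgroup. Its integral at $g=1$ is a non-zero vector independent of $z$. It remains to apply a suitable linear form.\qed

\begin{lemme}\label{cuspidal}
Two cuspidal representations $\rho'_1$ and $\rho'_2$ of $G'_n(\A)$ which agree at almost all places are isomorphic.
\end{lemme}

{\bf Proof.} Take $S\supset V$ outside which they are equal and spherical. Let $\alpha_v=(\alpha_{v,1},\dots,\alpha_{v,nd})$ be their Satake parameter at $v$, and let $q_v$ be the cardinality of the residue field. By unitarity, the parameter of the contragredient is $\bar\alpha_v$. Cauchy's identity for the Schur polynomials $s_\lambda$ gives
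$$L(z):=L^S(z,\rho'_1\times\tilde\rho'_2)=\prod_{v\notin S}\ \sum_\lambda|s_\lambda(\alpha_v)|^2q_v^{-|\lambda|z}.$$
This is a power series in $q^{-z}$ with non-negative coefficients, convergent for large ${\rm Re}\,z$. The partition $\lambda=(1,\dots,1)$ of $nd$ has $|s_\lambda(\alpha_v)|=1$, and $\sum_v q_v^{-1}$ diverges. So the abscissa of convergence $z_0$ is at least $1/nd$.

By Pringsheim's theorem $z_0$ is a singular point of $L(z)$, while $L(z+1)$ is holomorphic there. By lemma \ref{euler}, $\M(z)$ has a pole at $z_0$. We conclude by (E2).\qed

\begin{prop}\label{weak}
{\rm (a)} For $S$ large and any character $c$ of $\HS$, the set $\Pi'_c\subset DS'_n$ is finite.

{\rm (b)} For each $\pi'\in DS'_n$ there is a unique centered multiset $A(\pi')$ such that $\pi'_v=A(\pi')_v$ for almost all $v$.
\end{prop}

{\bf Proof.} We argue by induction on $n$.

(a) By lemma \ref{cuspidal}, $\Pi'_c$ contains at most one cuspidal representation. Any other element is a constituent of $\nu^{e_1}\rho'_1\times\dots\times\nu^{e_r}\rho'_r$, with $r\geq2$ and the $\rho'_i$ cuspidal, by (W1). The $A(\rho'_i)$ exist by induction. The multiset $\sum_i\nu^{e_i}A(\rho'_i)$ is determined by $c$, by \ref{split}. This leaves finitely many possibilities for the multisets $\nu^{e_i}A(\rho'_i)$. Each of these determines $e_i$, which is its mean, and then $\rho'_i$, by lemma \ref{cuspidal}. Finally, each of the induced representations has finitely many constituents which are spherical outside $S$.

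(b) Uniqueness was recalled in \ref{split}. Take a large set $S$ outside which $\pi'$ is spherical, and let $c$ be the character of $\pi'$. If $c$ is Eisenstein for $G_{nd}$, the assertion follows from \ref{split}. If $c$ is Eisenstein for $G'_n$, it follows by induction. Otherwise proposition \ref{identity} applies, thanks to (a). The right side of the identity is not identically zero, by linear independence of characters. So $\Pi_c$ contains some $MW(\tau,k)$, and we take $A(\pi')=[k]_\tau$.\qed

\medskip
For a sequence $\w=(\nu^{e_1}\rho'_1,\dots,\nu^{e_r}\rho'_r)$, put $A(\w)=\sum_i\nu^{e_i}A(\rho'_i)$. Its mean is $e(\w)$. By (W1) and \ref{split}, $A(\w)=A(\pi')$ for every word $\w$ of a discrete series $\pi'$. Together with (W2), this gives:

\medskip
(W4) If a non-zero form with a central character satisfies the inequalities of (W2), then $\nu^{-e(\w)}A(\w)$ is centered for at least one of its words $\w$.

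\subsection{The weak transfer is a discrete series}

We have to show that $A(\pi')$ consists of one segment. The first lemma locates the largest exponent in a word.

\begin{lemme}\label{last}
Let $\pi'$ be a discrete series, let $e$ be the largest exponent of $A(\pi')$, and let $(\sigma_1,\dots,\sigma_r)$ be a word of $\pi'$. Then all the exponents of $A(\sigma_1,\dots,\sigma_{r-1})$ are smaller than $e$.
\end{lemme}

{\bf Proof.} Assume $r\geq2$. Let $\mathcal W$ be the finite set of sequences $\w$ such that $(\w,\sigma_r)$ is a word of $\pi'$. They all have the same multiset $A(\w)$. The {\it vertices} of $\w$ are the origin and the points $(|\uu|,|\uu|e(\uu))$, where $\uu$ runs over the non-empty prefixes of $\w$, including $\w$. Let $C_\w$ be the smallest concave function on $[0,|\w|]$ whose graph lies on or above the vertices.

Choose $\w\in\mathcal W$ so that the integral of $C_\w$ is maximal. Among such choices, take one with the largest number of vertices on the graph of $C_\w$. These vertices cut $\w$ into pieces $\w_1,\dots,\w_l$, and the $e(\w_j)$ are the successive slopes of $C_\w$. By concavity and (W2), we have $e(\w_j)\leq e(\w_1)<0$.

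Fix $j$, and let $\psi$ be the form given by (W3) for the piece $\w_j$. Let $\uu$ be a word of $\psi$. Replacing $\w_j$ by $\uu$ gives an element $\w'$ of $\mathcal W$. Hence $A(\uu)=A(\w_j)$ and $e(\uu)=e(\w_j)$. The cutting points are still vertices of $\w'$, so $C_{\w'}\geq C_\w$. By our two choices, $C_{\w'}=C_\w$ and no other vertex of $\w'$ lies on the graph. This says that $e(\uu_1)<e(\uu)$ for every proper non-empty prefix $\uu_1$ of $\uu$.

So (W4) applies to $\psi$. By (C1), the exponents of $A(\w_j)$ are symmetric about $e(\w_j)<0$. If one of them were equal to $e$, another would be smaller than $-e$. This is impossible, since $A(\pi')$ is centered.\qed

\begin{lemme}\label{extension}
Let $\rho'$ be cuspidal and let $\pi'$ be a discrete series. Let $s$ and $k$ be the largest lengths of the segments of $A(\rho')$ and $A(\pi')$, and put $z_0=\frac{s+k}{2}$. Let $\mu$ be the number of pairs formed by a segment $[s]_\tau$ of $A(\rho')$ and a segment $[k]_\tau$ of $A(\pi')$ with the same $\tau$. Assume $\mu\geq1$.

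{\rm (a)} The operator $\M(z)$ has a pole of order at least $\mu$ at $z_0$.

{\rm (b)} There are a discrete series $\xi'$ and a real number $e$ such that every word of $\nu^e\xi'$ has the form $(\w,\nu^{z_0}\rho')$, with $\w$ a word of $\pi'$. In particular,
$$A(\pi')+\nu^{z_0}A(\rho')=\nu^eA(\xi').$$
\end{lemme}

{\bf Proof.} (a) For $S$ big enough,
$$L^S(z,\rho'\times\tilde\pi')=\prod L^S(z+e_1-e_2,\tau_1\times\tilde\tau_2),$$
the product being over $\nu^{e_1}\tau_1\in A(\rho')$ and $\nu^{e_2}\tau_2\in A(\pi')$. We have $z_0+e_1-e_2\geq1$, with equality only when $e_1=-\frac{s-1}{2}$ and $e_2=\frac{k-1}{2}$. By \ref{split}, the product has a pole of order $\mu$ at $z_0$, and it is finite and non-zero at $z_0+1$. Now apply lemma \ref{euler}.

(b) Let $\w=(\sigma_1,\dots,\sigma_r)$ be a word of $\pi'$. Let $i<r$, and write $\sigma_i=\nu^{e_i}\rho'_i$. By lemma \ref{last}, the exponents of $A(\sigma_i)$ are smaller than $\frac{k-1}{2}$. Those of $\nu^{z_0}A(\rho')$ are at least $\frac{k+1}{2}$. In particular $e_i<z_0$.

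We claim that the intertwining operator of $\nu^z\rho'\times\sigma_i$ is holomorphic at $z_0$. Suppose it is not. Apply (E1) to the pair $(\rho',\rho'_i)$ and twist by $\nu^{e_i}$. The term with $j=0$ is entire. So the leading coefficient at $z_0$ of some Eisenstein series is a non-zero form whose only word is $(\sigma_i,\nu^{z_0}\rho')$. It has a central character, and it satisfies (W2) because $e_i<z_0$. By (W4), $A(\sigma_i)+\nu^{z_0}A(\rho')$ is a twist of a centered multiset. But its exponents have a gap greater than $1$, contrary to (C3). The claim follows.

Let $j<r$, and consider the representation
$$\nu^z\rho'\times\nu^{\lambda_1}\sigma_1\times\dots\times\nu^{\lambda_r}\sigma_r.$$
The operator which moves the first block past the next $j$ blocks is a product of $j$ operators of rank one, depending on $z-\lambda_1,\dots,z-\lambda_j$. By the claim, it is holomorphic near $(z_0,0,\dots,0)$. Its action on components with polynomial factors is obtained by differentiation in the parameters. Hence $E_{\w,j}(z)$ is holomorphic at $z_0$ for all $j<r$.

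By (a), choose $\phi$ such that $\M(z)\phi_z$ has a pole at $z_0$. Its leading coefficient is a non-zero automorphic form, so it has a non-zero cuspidal component. Thus some $E_{\w,r}(z)$ has a pole at $z_0$. By (E1), $E(\phi,z)$ has a pole there too. Its leading coefficient $\varphi$ has a central character, and every word of $\varphi$ has the form $(\w,\nu^{z_0}\rho')$ with $\w$ a word of $\pi'$.

Such a word has positive mean, since $e(\w)=0$ and $z_0>0$. Its proper prefixes are prefixes of $\w$, so their means are at most $0$. Therefore (W2) applies to $\varphi$ and provides $\xi'$.\qed

\begin{prop}\label{segment}
For every discrete series $\pi'$, the multiset $A(\pi')$ is a single segment.
\end{prop}

{\bf Proof.} Suppose first that $\pi'$ is cuspidal. Let $k$ be the largest length of its segments, and apply lemma \ref{extension} with $\rho'=\pi'$. By (E2), $\mu=1$. So $A(\pi')=[k]_\tau+B$, where the exponents of $B$ have absolute value at most $\frac k2-1$. Comparing means in part (b) of the lemma gives $e=\frac k2$, and
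$$A(\xi')=[2k]_\tau+\nu^{k/2}B+\nu^{-k/2}B.$$
The exponents in the last two terms have absolute value at least $1$. By (C2), the centered multiset $A(\xi')$ is a single segment. Its largest exponent is $k-\frac12$, so it has $2k$ letters. Hence $B$ is empty.

Now let $\pi'$ be arbitrary, and let $k$ be as before. Take a word of $\pi'$, and let its last term be a twist of the cuspidal representation $\rho'$. By the first case, $A(\rho')=[s]_\tau$ for some $s$ and $\tau$. By lemma \ref{last}, every letter of $A(\pi')$ of exponent $\frac{k-1}{2}$ comes from this last term. So there is only one such letter, namely $\nu^{\frac{k-1}{2}}\tau$. Thus $A(\pi')=[k]_\tau+B$, where $B$ is centered and its exponents have absolute value less than $\frac{k-1}{2}$. By lemma \ref{extension} (b), the multiset
$$A(\pi')+\nu^{\frac{s+k}{2}}[s]_\tau=\nu^{s/2}[k+s]_\tau+B$$
is a twist of a centered one. Its extreme exponents are those of $\nu^{s/2}[k+s]_\tau$, so its center of symmetry is $\frac s2$. The exponents of $B$ are then symmetric both about $\frac s2$ and about $0$. Hence $B$ is empty.\qed

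\subsection{End of the proof of theorem \ref{main}}\label{end}

Let $\pi=MW(\tau,k)\in DS_{nd}$. Let $S$ be any large set outside which $\pi$ is spherical, and let $c$ be the character of $\pi$. If $c$ were Eisenstein for $G_{nd}$ or for $G'_n$, then $[k]_\tau$ would be a sum of at least two segments, by \ref{split} and proposition \ref{weak} (b). This contradicts (C2). So propositions \ref{identity} and \ref{weak} (a) give
$$\prod_{v\in S}\chi_{\pi_v}(g_v)=\sum_{\pi'\in\Pi'_c}m(\pi')\prod_{v\in S}\chi_{\pi'_v}(g'_v)\qquad(g_v\lra g'_v),$$
where the sum is finite. We now use linear independence of characters.

If $\pi$ is not $D$-compatible, the left side vanishes identically, and $\Pi'_c$ is empty. If $\pi$ is $D$-compatible, theorem \ref{local} shows that the left side is, up to sign, the character of
$$\bigotimes_{v\in V}\lj_v(\pi_v)\ \otimes\bigotimes_{v\in S\setminus V}\pi_v.$$
Then $\Pi'_c$ has exactly one element. This element has multiplicity one, and its components are $\lj_v(\pi_v)$ for $v\in V$ and $\pi_v$ for $v\notin V$.

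Conversely, let $\pi'\in DS'_n$. By proposition \ref{segment}, $A(\pi')=[k]_\tau$ for some $k$ and $\tau$. Set $\G(\pi')=MW(\tau,k)$. For $S$ big enough, $\pi'$ belongs to the set $\Pi'_c$ attached to this representation. The preceding paragraph gives (b), and it gives (a), the uniqueness of $\G$ being clear from \ref{split}. Since $\G(\pi')$ depends only on almost all the components of $\pi'$, and $\G$ is injective, we also get (c).\qed

\subsection{Classification of discrete series and automorphic representations}

Let $\tau$ be a cuspidal representation of $G_m(\A)$. Let $s_{\tau,D}$ be the least common multiple of the integers $s_{\tau_v,d_v}$, $v\in V$, of \ref{transfer}. Recall that $d$ is the least common multiple of the $d_v$. So $MW(\tau,k)$ is in the image of one of the maps $\G$ if and only if $s_{\tau,D}\mid k$.

\begin{prop}\label{classif}
{\rm (a)} The map $\tau\mapsto\rho'=\G^{-1}(MW(\tau,s_{\tau,D}))$ is a bijection from the cuspidal representations of the groups $G_m(\A)$, $m\geq1$, onto the cuspidal representations of the groups $G'_n(\A)$, $n\geq1$.

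{\rm (b)} Let $\rho'$ correspond to $\tau$, put $s=s_{\tau,D}$, and let $k\geq1$. The representation $\prod_{j=0}^{k-1}\nu^{s(\frac{k-1}{2}-j)}\rho'$ has a unique constituent $MW'(\rho',k)$ which is a discrete series, and $\G(MW'(\rho',k))=MW(\tau,ks)$. Every discrete series is obtained from a unique pair $(\rho',k)$. It is residual if and only if $k\geq2$.

{\rm (c)} If an automorphic representation of $G'_n(\A)$ is a constituent of $\nu^{e_1}\rho'_1\times\dots\times\nu^{e_r}\rho'_r$, with $\rho'_i$ cuspidal and $e_i$ real, then almost all of its local components determine the pairs $(\rho'_i,e_i)$ up to permutation.
\end{prop}

{\bf Proof.} Let $\rho'=\G^{-1}(MW(\tau,s))$, with $s=s_{\tau,D}$. Let $(\nu^{e_i}\rho'_i)_i$ be a word of $\rho'$. Then $\sum_i\nu^{e_i}A(\rho'_i)=[s]_\tau$. So $A(\rho'_i)=[s_i]_\tau$ with $\sum_i s_i=s$. Each $s_i$ is divisible by $s$, so the word has one term. Hence $\rho'$ is cuspidal.

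Starting from $\rho'$, apply lemma \ref{extension} (b) repeatedly. For each $k$ we obtain a discrete series whose only word is
$$(\nu^{-s\frac{k-1}{2}}\rho',\ \nu^{-s\frac{k-3}{2}}\rho',\dots,\ \nu^{s\frac{k-1}{2}}\rho').$$
Its multiset is $[ks]_\tau$. It is a constituent of the representation in (b), by (W1), and it is the only discrete one, by theorem \ref{main} (c). For $k\geq2$ it has a non-zero proper constant term, so by multiplicity one it is residual. By theorem \ref{main} (a), these representations exhaust the discrete series, without repetition. This proves (a) and (b).

For (c), let $\tau_i$ correspond to $\rho'_i$. By \ref{split}, the multiset $\sum_i\nu^{e_i}[s_{\tau_i,D}]_{\tau_i}$ is determined. A letter of largest exponent is the top of one of the summands. It determines this summand, whose length depends only on $\tau_i$. We remove the summand and repeat.\qed

\medskip
Every irreducible automorphic representation is a constituent of a representation as in (c), by [La2]. So it has a well defined cuspidal support.

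\subsection{Further comments}

Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Let $\sigma$ be an irreducible $\ell$-adic representation of the absolute Galois group of $F$, unramified almost everywhere, with determinant of finite order. L. Lafforgue attaches to it a cuspidal representation $\tau(\sigma)$ of $G_{\dim\sigma}(\A)$. This is a bijection onto the cuspidal representations with central character of finite order. He also proves that all cuspidal representations of the groups $G_m(\A)$ are tempered at every place ([Laf2], theorems VI.9 and VI.10).

\begin{cor}\label{galois}
{\rm (a)} The cuspidal representations of $G'_n(\A)$ with central character of finite order are in bijection with the classes of $\sigma$ as above such that $s_{\tau(\sigma),D}\cdot\dim\sigma=nd$.

{\rm (b)} Let $\pi'\in DS'_n$. If $\G(\pi')$ is cuspidal, then $\pi'$ is tempered at every place. Otherwise it is tempered at no place outside $V$.
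\end{cor}

{\bf Proof.} (a) The map $\G$ preserves central characters, and the central character of $MW(\tau,s)$ is the $s$-th power of that of $\tau$. So (a) follows from proposition \ref{classif} (a).

(b) At places outside $V$, this follows from Lafforgue's theorem and the description of $MW(\tau,k)_v$ as a Langlands quotient. Let $v\in V$, and suppose that $\G(\pi')$ is cuspidal. Then $\G(\pi')_v$ is induced from square integrable representations. The transfer commutes with induction and preserves square integrability ([Ba1], section 2). So $\pi'_v$ is tempered.\qed

\section{Bibliography}

\noindent[AC] J. Arthur, L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, Princeton Univ. Press, 1989.

\noindent[Ba1] A. I. Badulescu, Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations, with an appendix by N. Grbac, {\it Invent. Math.} 172 (2008), 383-438.

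\noindent[Ba2] A. I. Badulescu, Un r\'esultat de transfert et un r\'esultat d'int\'egrabilit\'e locale des caract\`eres en caract\'eristique non nulle, {\it J. reine angew. Math.} 565 (2003), 101-124.

\noindent[BHLS] A. I. Badulescu, G. Henniart, B. Lemaire, V. S\'echerre, Sur le dual unitaire de $GL_r(D)$, {\it Amer. J. Math.} 132 (2010), 1365-1396.

\noindent[BL] J. Bernstein, E. Lapid, On the meromorphic continuation of Eisenstein series, {\it J. Amer. Math. Soc.} 37 (2024), 187-234.

\noindent[BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, Isolation of the cuspidal spectrum, with applications to the Gan-Gross-Prasad conjecture, {\it Ann. of Math.} 194 (2021), 519-584.

\noindent[BRe] A. I. Badulescu, D. Renard, Unitary dual of $GL(n)$ at archimedean places and global Jacquet-Langlands correspondence, {\it Compositio Math.} 146 (2010), 1115-1164.

\noindent[BRo] A. I. Badulescu, Ph. Roche, Global Jacquet-Langlands correspondence for division algebras in characteristic $p$, {\it Int. Math. Res. Not.} (2017); arXiv:1302.5289.

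\noindent[DKV] P. Deligne, D. Kazhdan, M.-F. Vign\'eras, Repr\'esentations des alg\`ebres centrales simples $p$-adiques, in {\it Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.

\noindent[JL] H. Jacquet, R. P. Langlands, {\it Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\noindent[JS] H. Jacquet, J. A. Shalika, On Euler products and the classification of automorphic representations I, II, {\it Amer. J. Math.} 103 (1981), 499-558 and 777-815.

\noindent[Lab] J.-P. Labesse, {\it Noninvariant base change identities}, M\'em. Soc. Math. France 61, 1995.

\noindent[Laf1] L. Lafforgue, {\it Chtoucas de Drinfeld et conjecture de Ramanujan-Petersson}, Ast\'erisque 243, 1997.

\noindent[Laf2] L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, {\it Invent. Math.} 147 (2002), 1-241.

\noindent[La1] R. P. Langlands, {\it Euler products}, Yale Univ. Press, 1971.

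\noindent[La2] R. P. Langlands, On the notion of an automorphic representation, Proc. Sympos. Pure Math. 33, part 1 (1979), 203-207.

\noindent[Le1] B. Lemaire, Int\'egrabilit\'e locale des caract\`eres-distributions de $GL_N(F)$ o\`u $F$ est un corps local non-archim\'edien de caract\'eristique quelconque, {\it Compositio Math.} 100 (1996), 41-75.

\noindent[Le2] B. Lemaire, Int\'egrabilit\'e locale des caract\`eres tordus de $GL_n(D)$, {\it J. reine angew. Math.} 566 (2004), 1-39.

\noindent[LRS] G. Laumon, M. Rapoport, U. Stuhler, $\mathcal D$-elliptic sheaves and the Langlands correspondence, {\it Invent. Math.} 113 (1993), 217-338.

\noindent[Lu] Y.-D. Lu, Approche non-invariante de la correspondance de Jacquet-Langlands: analyse g\'eom\'etrique, arXiv:2410.10059.

\noindent[LV] E. Lindenstrauss, A. Venkatesh, Existence and Weyl's law for spherical cusp forms, {\it Geom. Funct. Anal.} 17 (2007), 220-251.

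\noindent[MW1] C. Moeglin, J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, {\it Ann. Scient. \'Ec. Norm. Sup.} 22 (1989), 605-674.

\noindent[MW2] C. Moeglin, J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, Cambridge Univ. Press, 1995.

\noindent[Pi] R. S. Pierce, {\it Associative algebras}, Grad. Texts in Math. 88, Springer, 1982.

\noindent[Sh] J. A. Shalika, The multiplicity one theorem for $GL_n$, {\it Ann. of Math.} 100 (1974), 171-193.

\noindent[Ta] M. Tadi\'c, Representation theory of $GL(n)$ over a $p$-adic division algebra and unitarity in the Jacquet-Langlands correspondence, {\it Pacific J. Math.} 223 (2006), 167-200.

\end{document}
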